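\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\tr}{tr}
\newcommand{\eps}{\varepsilon}
\newcommand{\m}{\mathfrak m}

\begin{document}

\title{An optimal Penrose type inequality for asymptotically hyperbolic
manifolds with untrapped boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We bound from below the mass of an asymptotically hyperbolic manifold of any
dimension $n\geq3$, with scalar curvature at least $-n(n-1)$, in terms of the
area and the maximal mean curvature of an outer-minimizing boundary. The mean
curvature may exceed $n-1$, and equality holds outside every symmetry sphere of
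an anti-de Sitter--Schwarzschild space of positive mass. The Penrose
inequalities for horizons of mean curvature $n-1$ and $0$ are special cases.
\end{abstract}

\section{Introduction}

The mass of a time-symmetric initial data set is read off at infinity, and
Penrose type inequalities estimate it from below by the geometry of an inner
boundary $\Gamma$. Let $A$ be the area of $\Gamma$, let $\omega_{n-1}$ be the
area of the unit sphere, and put $\lambda_0=(A/\omega_{n-1})^{1/(n-1)}$. For
asymptotically flat manifolds with nonnegative scalar curvature and an
outermost minimal boundary, the bound $\m\geq\lambda_0^{n-2}/2$ is due to
Huisken--Ilmanen \cite{HI} and Bray \cite{Br} if $n=3$, to Bray--Lee \cite{BL}
if $n\leq7$, and to Bi--Zhu \cite{BZ} in general.

In the asymptotically hyperbolic setting there are two classical conjectures.
They are the cases $h=1$, posed by Wang \cite{Wa}, and $h=0$ of
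\begin{equation}\label{main}
\m\geq\tfrac12\left[\lambda_0^{n-2}+(1-h^2)\lambda_0^n\right],
\end{equation}
where $\Gamma$ has mean curvature $(n-1)h$. De Lima and Gir\~ao \cite{dLG1}
proved the case $h=1$ for balanced graphs in $\mathbb H^{n+1}$ which meet a
balanced horosphere orthogonally along a mean convex hypersurface. For $h=0$,
graphs are treated in \cite{DGS,dLG2,Ha} and perturbations of the model in
\cite{Am}. A bound with a suboptimal constant is given in \cite{ABKK}.
Recently OpenAI proved the asymptotically flat spacetime Penrose inequality
\cite{O1}. In dimension three they also proved versions for maximal
asymptotically hyperbolic data \cite{O2}, which include $h=0$, and for a class
of hyperboloidal data \cite{O3}, which is the setting of $h=1$.

All these results concern trapped boundaries. Our main interest is the range
$h>1$, where $\Gamma$ is no longer trapped. Mass bounds for untrapped
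boundaries have been obtained by attaching collars, under conditions on the
intrinsic curvature of $\Gamma$; see \cite{MM,EKM} for the asymptotically flat
case. Here we prove (\ref{main}) in all dimensions and for every $h$ for which
its right-hand side is nonnegative (Theorem \ref{thm}), with no condition on
the intrinsic geometry of $\Gamma$. For $n=3$ this says that the Hawking mass
of an outer-minimizing surface of constant mean curvature, if nonnegative, is
at most the total mass. This cannot be deduced from Geroch monotonicity,
because Neves \cite{N} showed that along the inverse mean curvature flow the
Hawking mass may end up above the total mass.

The proof handles all $h$ at once and uses no earlier Penrose inequality. We do
run the inverse mean curvature flow, but what we carry along it is the
existence of a fill-in for suitably dilated boundary data. Far out, the
positive mass theorem gives an inequality which depends on the non-round limit
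of the flow. A sharp inequality of Del Pino--Dolbeault \cite{DD} removes this
dependence. Measuring mass by fill-ins of rescaled data is an idea of Jauregui
\cite{J}. The whole argument may be seen as a nonlinear counterpart of the way
Brendle--Hung--Wang \cite{BHW} combine the flow with the Heintze--Karcher
inequality. The latter is replaced by Proposition \ref{transfer}, which builds
on the use of Jang's equation by Schoen--Yau \cite{SY}, Liu--Yau \cite{LY} and
Bray--Khuri \cite{BK}. Graph deformations with a small conformal cost are also
central in \cite{O1,O2}.

\section{Preliminaries and statement of the results}

Throughout, $n\geq3$ and $k=n-1$.

\subsection{The mass of an asymptotically hyperbolic manifold}

Let $b=\rho^{-2}dr^2+r^2\gamma_0$ be the hyperbolic metric, where
$\rho=\sqrt{1+r^2}$ and $\gamma_0$ is the round metric on $\mathbb S^k$.

\begin{definition}\label{ah}
A smooth, connected, orientable, complete manifold $(M^n,g)$ with compact
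boundary is \emph{asymptotically hyperbolic (AH)} if the complement of a
compact set has a chart $\Psi$ onto $\{r>r_0\}$ in which $e=g-b$ and its
$b$-covariant derivatives are $O(r^{-\tau})$ for some $\tau>\max\{2,n/2\}$, and
$\rho(R_g+nk)$ is integrable. Such a chart is called \emph{admissible}.
\end{definition}

The conformally compact manifolds of \cite{Wa} have $\tau=n$. Following
\cite{CH}, set
\[
\m_\Psi=\frac1{2k\omega_{k}}\lim_{r\to\infty}\int_{S_r}
\bigl(\rho(\Div_be-d\tr_be)-i_{\nabla\rho}e+(\tr_be)\,d\rho\bigr)(\nu_r).
\]
This is the time component of a vector $P\in\mathbb R^{1,n}$ on which the
isometries of $b$ act by Lorentz transformations. We put
$\m_{(M,g)}=\inf_\Psi\m_\Psi$. This number is nonnegative exactly when $P$ is
future causal or zero, and it is then the Lorentzian length of $P$. We use the
\emph{positive mass theorem}: if $M$ is AH without boundary and $R_g\geq-nk$,
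then $\m_\Psi\geq0$. See \cite{Wa,CH} for spin manifolds and
\cite[Theorem 1.1]{HKLZ} in general. If the manifold in Theorem \ref{thm} is
spin, only the spin case is needed.

\subsection{A description of the result}

The boundary $\Gamma$ may be disconnected. Its mean curvature $H$ is taken with
respect to the normal pointing into $M$. It is \emph{outer-minimizing} if no
hypersurface enclosing it has smaller area.

\begin{theorem}\label{thm}
Let $(M^n,g)$ be AH with $R_g\geq-n(n-1)$. Suppose that its boundary $\Gamma$
is outer-minimizing, has area $A>0$, and satisfies $H\leq(n-1)h$ for a constant
$h\geq0$. If
\[
\mathfrak M:=\frac12\left[\Bigl(\frac A{\omega_{n-1}}\Bigr)^{\frac{n-2}{n-1}}
+(1-h^2)\Bigl(\frac A{\omega_{n-1}}\Bigr)^{\frac n{n-1}}\right]
\]
is nonnegative, then $\m_{(M,g)}\geq\mathfrak M$.
\end{theorem}

\begin{remark}
The bound is attained for every such pair $(A,h)$, by the metric
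$(1+r^2-2\mathfrak Mr^{2-n})^{-1}dr^2+r^2\gamma_0$ on $\{r\geq\lambda_0\}$. If
$\mathfrak M<0$, the same metric has past-directed $P$ and
$\m_{(M,g)}=-\infty$, so the range of $h$ is optimal too. Neves' examples
\cite{N} show that $\max H^2$ cannot be replaced by the average of $H^2$.
\end{remark}

\begin{remark}
The case $h=1$ is the inequality of \cite{dLG1}. The embedding, graph,
balancing and convexity hypotheses made there are replaced by the usual
outer-minimizing condition. For AH hypersurfaces of $\mathbb H^{n+1}$, the
horosphere may now be replaced by any totally umbilic hypersurface, geodesic
spheres included. We note that Definition \ref{ah} asks for more derivatives
than \cite{dLG1} and, if $n=3$, for faster decay. We do not classify the cases
of equality.
\end{remark}

\section{The geometry of stretched metrics}

Let $f$ be a function on $(M,g)$. Where $p=|\nabla f|>0$, put
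$\nu=\nabla f/p$. Let $\gamma$, $B$, $H$ and $D$ denote the induced metric,
second fundamental form, mean curvature and gradient of the level sets. For a
function $W>0$ write
\[
w=\log W,\qquad \beta=1-W^{-2},\qquad S=W^2-1,\qquad
\bar g=g+S\,\nu\otimes\nu .
\]

\begin{proposition}
The level sets have mean curvature $H/W$ in $\bar g$, and
\begin{equation}\label{bar}
R_{\bar g}=R_g+\beta(2\nu H+H^2+|B|^2)+H\,\nu\beta
-2\Div_{\bar g}Dw+2\langle Dw,D\log p\rangle .
\end{equation}
Let $\hat g=e^{2\sigma}\bar g$, where $Z=w+k\sigma$ is a function of $f$. Put
$Q=\beta H-kW^{-2}\nu\sigma$ and $Y=H-Q$. Then the level sets have mean
curvature $e^{-\sigma}WY$ in $\hat g$, and
\begin{equation}\label{hat}
\begin{split}
e^{2\sigma}R_{\hat g}={}&R_g+\beta|\mathring B|^2+2\nu Q-2Y\nu Z
+\tfrac nk(SY^2+Q^2)\\
&+2\langle Dw,D\log p\rangle-\tfrac{k-1}k|Dw|^2 .
\end{split}
\end{equation}
\end{proposition}

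\begin{proof}
The Gauss and Riccati equations give
\begin{equation}\label{fol}
R_g=R_\gamma-2\nu H-H^2-|B|^2-2p\,\Delta_\gamma p^{-1}.
\end{equation}
In $\bar g$, each of $\nu,H,B,p$ is divided by $W$. Since
$\Div_{\bar g}Dw=\Delta_\gamma w+\langle Dw,Dw-D\log p\rangle$, subtraction
gives (\ref{bar}).

The conformal change adds
$-2k\Delta_{\bar g}\sigma-k(k-1)|\nabla\sigma|^2_{\bar g}$. As $kD\sigma=-Dw$,
its tangential part is $2\Div_{\bar g}Dw-\frac{k-1}k|Dw|^2$. By (\ref{fol}),
the terms involving mean curvatures contribute
\[
2\nu H+\tfrac nkH^2-2W^{-1}e^{\sigma}\nu(e^{-\sigma}WY)-\tfrac nkW^2Y^2
=2\nu Q+2Y\nu(\sigma-w)+\tfrac nk(H^2-W^2Y^2).
\]
Substituting $\sigma-w=n\sigma-Z$ and $k\nu\sigma=SY-Q$ gives (\ref{hat}).
\end{proof}

Fix $0<m_1<\lambda_0^{n-2}$ and define functions of $t\geq0$ by
\[
\lambda=\lambda_0e^{t/k},\quad \beta_*=m_1\lambda^{2-n},\quad
e^{(n-2)\sigma_*}=1-\beta_*,\quad \hat\lambda=e^{\sigma_*}\lambda,\quad
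U=k\log\hat\lambda .
\]
Then $\hat\lambda^{n-2}=\lambda^{n-2}-m_1$. With $W_*,S_*,Z_*$ defined
accordingly, $Z_*'=nS_*/2k$ and $U'=W_*^2$. Let $u\geq0$ have no critical
points. From now on $\hat g$ denotes the metric given by $f=u$,
$\beta=\beta_*(u)$, $\sigma=\sigma_*(u)$. Then $Q=\beta_*(H-p)$ and
\begin{equation}\label{model}
e^{2\sigma_*}R_{\hat g}\geq R_g+2\nu Q+\tfrac nkS_*Y(Y-p),\qquad
\hat H=\frac Yp\,|\nabla U|_{\hat g}.
\end{equation}
In particular, if $u$ is an inverse mean curvature flow, that is $H=p$, then
$e^{2\sigma_*}R_{\hat g}\geq R_g$ and $U$ is an inverse mean curvature flow for
$\hat g$. This survives the elliptic regularization of \cite{HI}.

\begin{proposition}\label{reg}
On a compact region let $0\leq u\leq C$, $|\nabla u|\leq C$ and
\begin{equation}\label{eqreg}
\Div(\nabla u/\bar p)=\bar p,\qquad \bar p=\sqrt{p^2+\eps^2},\qquad 0<\eps\le1.
\end{equation}
Put $x=p/\bar p$, and let $\hat g_\eps$ be given by $\beta=\beta_*(u)x^2$ and
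$Z=Z_*(u)$. This metric is smooth and uniformly equivalent to $g$, and
$\sigma\geq\sigma_*(u)$. There are smooth vector fields $q,V$ such that, with
respect to $\hat g_\eps$,
\begin{gather}
R_{\hat g_\eps}\geq e^{-2\sigma}R_g+\Div q-O(\eps),\qquad |q|=O(\eps),
\label{regR}\\
|V|\leq1,\qquad V(U)=|\nabla U|+O(\eps),\qquad \Div V=|\nabla U|+O(\eps).
\label{cal}
\end{gather}
\end{proposition}

\begin{proof}
The first assertions hold because $x\nu=\nabla u/\bar p$ is smooth and $x<1$.
By (\ref{eqreg}), regular points of $u$ are dense, so we compute there. Put
$y=-\nu x$. The equation reads $xH=\bar p+y$, whence
\[
Q=p\bigl(\beta_*+\tfrac12\beta_*'x^2-(1-\beta_*x^2)Z_*'\bigr)
=(\beta_*-Z_*')\,\eps x\sqrt{1-x^2}.
\]
We have $Dw=\frac{\beta(1-x^2)}{1-\beta}D\log p$, with a coefficient in
$[0,1]$. So the second line of (\ref{hat}) is nonnegative. Next, $S=x^2S_1$
with $S_1=\beta_*W^2$. Moreover $\bar p(S_*-S_1)=O(\eps)$ and
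$\bar py=-\eps\,\nu(\arcsin x)$. Thus
\[
SY^2-S_*pY=S_1y^2+S_*\bar py+O(\eps)(1+|y|).
\]
With $G=2Q-\frac nkS_*\eps\arcsin x=O(\eps x)$, we get
\[
e^{2\sigma}R_{\hat g_\eps}\geq R_g+\nu G+\tfrac nkS_1y^2-O(\eps)(1+|y|).
\]
The field $q=e^{-2\sigma}G\nu$ is smooth, since $G$ is odd in $x$. As $xH$,
$\nu w$ and $\nu\sigma$ are $O(1+|y|)$, its divergence is
$e^{-2\sigma}\nu G+O(\eps)(1+|y|)$. The term $S_1y^2$ absorbs the errors
containing $|y|$, which proves (\ref{regR}).

Let $V=e^{k\sigma_*-n\sigma}W^{-1}\nabla u/\bar p$. It is parallel to
$\nabla U$ and has length $xW/W_*\leq1$. Also $(1-xW/W_*)p=O(\eps)$. Finally,
$\Div_g(e^{-u}\nabla u/\bar p)=O(\eps)$ gives
$\Div_{\hat g_\eps}(e^{-U}V)=O(\eps)$. This proves (\ref{cal}).
\end{proof}

\section{Fill-ins and their propagation}

\begin{definition}
Let $\gamma$ be a metric and $H$ a function on a closed $k$-manifold $\Sigma$,
and let $a>0$. We call $(\gamma,H)$ \emph{$a$-fillable} if there are compact
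manifolds $(\Omega_j,g_j)$ with boundary $\Sigma$ and $R_{g_j}>-nka-1/j$, whose
induced metrics converge smoothly to $\gamma$ and whose outward mean curvatures
exceed $H-1/j$. A hypersurface is $a$-fillable if its induced data are.
\end{definition}

This property passes to smooth limits of $(\gamma,H,a)$. By scaling,
$(\gamma,H)$ is $a$-fillable if and only if $(a\gamma,H/\sqrt a)$ is
$1$-fillable. We record two further facts.

\smallskip\noindent
(F1) \emph{If a compact region has $R\geq-nka$ and its inner boundary is
$a$-fillable, then so is its outer boundary.} Indeed, a $C^2$-small change near
the inner boundary matches its metric with that of $\partial\Omega_j$ and makes
its mean curvature strictly smaller. Such a corner can be smoothed in an
arbitrarily small neighborhood with an arbitrarily small loss of scalar
curvature \cite[Theorem 5]{BMN}.

\smallskip\noindent
(F2) \emph{If $\Sigma$ bounds a compact manifold and $H<k$, then
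$(\Lambda^2\gamma,H)$ is $1$-fillable for all large $\Lambda$.} To see this,
take the collar $ds^2+\Lambda^2\varphi(s)^2\gamma$ on $[-l,0]$, where
$\varphi(0)=1$ and $\eta=\varphi'/\varphi$ rises slowly from $0$ to a constant
between $\max H/k$ and $1$. Its scalar curvature is
$O(\Lambda^{-2})-2k\eta'-nk\eta^2>-nk$. Cap it with a multiple, of order
$\Lambda^2$, of a fixed metric which is a product near the boundary.

\begin{proposition}\label{transfer}
If $(\gamma,H)$ is $a$-fillable, $0<\delta<a$ and $H>k\sqrt\delta$, then
$(\gamma,\sqrt{H^2-k^2\delta})$ is $(a-\delta)$-fillable.
\end{proposition}

\begin{proof}
By approximation, assume that $(\gamma,H)$ are the boundary data of a compact
$(\Omega,g)$ with $R_g>-nka$. Put $P=k\sqrt\delta$ and $a_1=a-\delta$. Below,
$\eps$ is small and $C$ does not depend on $\eps$.

\emph{Step 1: a Jang type equation.} With $\mu=\eps^{1/\eps}$, associate to a
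function $f$
\[
W=(1+p^2/\mu^2)^{\eps/2},\qquad s=\sqrt\beta,\qquad c=\frac\eps{\eps+S},\qquad
z=\frac{\nu w}s-\frac Pk .
\]
Thus $dw=\vartheta\,d\log p$, where $\vartheta=\eps p^2/(\mu^2+p^2)\leq\eps$.
We solve
\begin{equation}\label{jang}
sH+cz=P+f\ \text{ in }\Omega,\qquad f=0\ \text{ on }\partial\Omega,
\end{equation}
where $H$ refers to the level sets of $f$. Explicitly,
\[
\frac sp\Bigl(\Delta f-\bigl(1-\tfrac{c\vartheta}\beta\bigr)
\nabla^2f(\nu,\nu)\Bigr)=P\bigl(1+\tfrac ck\bigr)+f .
\]
The functions $s/p$, $c$ and $c\vartheta/\beta$ are positive and smooth in
$p^2$, and the last two equal $1$ at $p=0$. So this is a smooth quasilinear
elliptic equation. The maximum principle gives $-nP/k\leq f\leq0$.

If $p\geq1$ then $W\geq1/\eps$, so $s$ is close to $1$ and $c$ is close to $0$.
Since $H>P$ on $\partial\Omega$, the function
$-C\operatorname{dist}(\cdot,\partial\Omega)$ is a lower barrier in a fixed
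collar. At an interior maximum of $p$ we have $\nabla_{\nabla f}\nabla f=0$.
Differentiating the equation along $\nabla f$ and commuting derivatives gives
$p^2\leq-sp\operatorname{Ric}(\nu,\nu)$ there. Hence $p\leq C$. The continuity
method in the parameter $P$, with \cite[Chapter 13]{GT}, now gives a smooth
solution. The metric $\bar g$ is smooth, and
\begin{equation}\label{small}
W\leq C/\eps,\qquad |df|_{\bar g}=p/W\leq\eps p^{1-\eps}\leq C\eps .
\end{equation}

The field $q=Dw+czs\nu$ extends smoothly across $\{p=0\}$, and
$|q|_{\bar g}^2\leq|Dw|^2+\eps cz^2$. By (\ref{bar}),
\[
R_{\bar g}\geq R_g+2s\,\nu(sH)+\tfrac nk(sH)^2-2\Div_{\bar g}Dw
+\tfrac2\eps|Dw|^2 .
\]
Use $sH=P+f-cz$ and $\Div_{\bar g}(s\nu)=sH+z+P/k$. The second and third terms
on the right then add up to
\[
2sp-2\Div_{\bar g}(czs\nu)+\tfrac nk(P+f)^2-\tfrac2kfcz
-\tfrac{k-1}kc^2z^2+2cz^2 .
\]
Since $c\leq1$, it follows that
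\begin{equation}\label{jangR}
R_{\bar g}\geq R_g+nk\delta+\tfrac{2n}kPf+\eps^{-1}|q|_{\bar g}^2
-2\Div_{\bar g}q .
\end{equation}
This also holds in the interior of $\{p=0\}$, where $f=-nP/k$, and hence
everywhere. On $\partial\Omega$, $\nu$ is the outward normal by Hopf's lemma.
With $\bar\nu=\nu/W$,
\begin{equation}\label{LY}
\bar H-\bar g(q,\bar\nu)=W(H-sP)\geq\sqrt{H^2-P^2}.
\end{equation}

\emph{Step 2: a conformal correction.} Fix $\theta>0$. Attach to
$\partial\Omega$ a collar $\mathcal C$ of positive scalar curvature with inner
data $(\gamma,H_1)$, where $H_1=\sqrt{H^2-P^2}-\theta$. The metric
$dt^2+(1+2H_1t/k-C_0t^2)\gamma$ with $C_0$ large will do. Take $\mathcal C$ as
thin as we please, independently of $\eps$. Extend $\bar g$ by the collar
metric, and $f,q$ by zero. All operators now refer to $\bar g$. Put
$K=P/(k^2a_1)$ and $q_1=q-kK\nabla f$, and minimize
\[
\int_{\Omega\cup\mathcal C}\Bigl(16\eps|\nabla\zeta|^2
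+4\zeta\langle q_1,\nabla\zeta\rangle+\frac{|q_1|^2}{2\eps}\zeta^2\Bigr)
+16na_1\eps\int_\Omega(\zeta-1)^2
\]
subject to $\zeta=1$ on the outer boundary. The first integrand is at least
$8\eps|\nabla\zeta|^2$, so there is a unique minimizer. It is nonnegative by
comparison with $|\zeta|$, and positive by the weak Harnack inequality. It is
continuous, smooth up to $\partial\Omega$ from both sides, and harmonic in
$\mathcal C$.

Let $\sigma_1=(8\eps/k)\log\zeta$, $\sigma=\sigma_1-Kf$ and
$g'=e^{2\sigma}\bar g$. For $\eps\leq1/8$,
\[
-2k\Delta\sigma_1-2k(k-1)|\nabla\sigma_1|^2\geq-16\eps\,\Delta\zeta/\zeta .
\]
So $R_{g'}>0$ in $\mathcal C$. In $\Omega$, (\ref{small}), (\ref{jangR}) and
the Euler--Lagrange equation give, for small $\eps$,
\begin{align*}
e^{2\sigma}R_{g'}
&\geq R_g+nk\delta+\tfrac{2n}kPf-C\eps+16na_1\eps(\zeta^{-1}-1)\\
&>-nka_1(1+2\sigma)\geq-nka_1e^{2\sigma},
\end{align*}
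where we used $\zeta^{-1}-1\geq-\log\zeta$. The natural transmission condition
says that $q+k\nabla\sigma$ has continuous normal component across
$\partial\Omega$. By (\ref{LY}), the $g'$-mean curvature of $\partial\Omega$ is
strictly larger from inside than from outside. So the corner can be smoothed as
in (F1).

Comparison with a fixed cutoff function supported in $\mathcal C$ shows that
the minimum above is at most $C$. By (\ref{small}) and the Poincar\'e
inequality, $\|\zeta\|_{L^2(\mathcal C)}\leq C/\eps$. Now $\zeta$ is positive
and harmonic in $\mathcal C$, with outer boundary value $1$. Hence, near the
middle slice of $\mathcal C$, we have $C^{-1}\leq\zeta\leq C/\eps$, and the
derivatives of $\log\zeta$ are bounded. So $\sigma\to0$ smoothly there as
$\eps\to0$, and this slice is $a_1$-fillable. Let the width of $\mathcal C$,
and then $\theta$, tend to zero.
\end{proof}

\begin{proposition}\label{prop}
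Let a compact region be smoothly foliated by closed hypersurfaces $\Sigma_t$,
$t\in[t',t'']$, with $H>0$. Let $a(t)>0$ be smooth and nonincreasing, and
suppose that
\begin{equation}\label{propeq}
R\geq-nka+k^2|\nabla a|/H .
\end{equation}
If $\Sigma_{t'}$ is $a(t')$-fillable, then $\Sigma_{t''}$ is $a(t'')$-fillable.
\end{proposition}

\begin{proof}
Fix $\theta>0$ and take a partition $\{t_i\}$ of mesh $\eps$. On
$[t_i,t_{i+1}]$ use $\bar g$ with $\beta=-k^2(a(t_i)-a)/H^2$. By (\ref{bar}),
\[
R_{\bar g}=R-k^2|\nabla a|/H+O(\eps)\geq-nk(a(t_i)+\theta)
\]
for small $\eps$. The data of $\Sigma_{t_i}$ are unchanged, and on
$\Sigma_{t_{i+1}}$ the square of the mean curvature increases by
$k^2(a(t_i)-a(t_{i+1}))$. By (F1), Proposition \ref{transfer} and induction,
each $\Sigma_{t_i}$ is $(a(t_i)+\theta)$-fillable. Let $\theta\to0$.
\end{proof}

\section{The weak inverse mean curvature flow}

In this section $(M,g)$ is AH with $R_g\geq-nk$, and $\Gamma$ is strictly
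outer-minimizing with $H>0$. Note that $\Gamma$ bounds a compact manifold,
namely a truncated copy of $M$ capped by a ball. For large $L$ put
$g^L=b+\chi(r/L)(g-b)$, where $\chi=1$ on $[0,1]$ and $\chi=0$ on $[2,\infty)$.
Large coordinate spheres are mean convex, so $\Gamma$ remains strictly
outer-minimizing.

By \cite[Theorem 3.1]{HI}, $g^L$ has a proper weak inverse mean curvature flow
$u\geq0$ starting at $\Gamma$. It is Lipschitz uniformly in $L$, and is a
locally uniform limit of solutions $u_j$ of (\ref{eqreg}) with $\eps_j\to0$ and
locally bounded gradients. In particular, $u$ solves $H=|\nabla u|$ in the
viscosity sense, for test functions with nonzero gradient. By
\cite[Lemmas 1.6 and 2.4]{HI}, $\Sigma_t=\partial\{u<t\}$ has area $e^tA$, and
the flow is smooth on some interval $[0,2t_0]$.

\begin{proposition}\label{end}
There are $C$ and $t_1$, independent of $L$, with the following properties.
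\begin{enumerate}
\item[(a)] $|u-k\log r|\leq C$ on the end.
\item[(b)] On $\{u>t_1-1\}$, $u$ is smooth, $|\nabla u|\geq1$, and each
derivative of $u$ is bounded independently of $L$.
\item[(c)] $u_j\to u$ smoothly on compact subsets of
$\{0<u<2t_0\}\cup\{u>t_1-1\}$.
\item[(d)] For large $t$, $\Sigma_t=\{r=\lambda(t)F_t\}$, where $F_t\to F$ in
$C^\infty(\mathbb S^k)$ and $\int F^k=\omega_k$.
\end{enumerate}
\end{proposition}

\begin{proof}
For large $r$, $k\log r+r^{-1}$ is a subsolution and $k\log r-r^{-1}$ is a
supersolution. So (a) follows from the comparison principle
\cite[Theorem 2.2]{HI}.

Take $x_i\to\infty$ and any values $L_i$ of $L$. After recentering,
$u-u(x_i)$ subconverges to a weak flow $v$ on the half-space model $\{y>0\}$ of
$\mathbb H^n$, with $|v+k\log y|\leq C$. Let $v^*$ be its reflection in a
totally geodesic hemisphere. Below the hemisphere, $\{\min(v^*,t)-\theta>v\}$
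is relatively compact for all $t$ and all $\theta>0$. By comparison,
$v^*\leq v$ there. Letting hemispheres tend to a vertical hyperplane from
either side, we find that $v$ depends only on $y$. Horospheres have $H=k$. So
$v+c\log y$ has no local minimum if $0<c<k$ and no local maximum if $c>k$.
Together with the bound on $v+k\log y$, this forces
$v=-k\log y+\text{const}$.

Thus, on balls of fixed radius far out, $u$ is arbitrarily $C^0$-close to a
smooth flow by nearly horospherical hypersurfaces, such as the one starting at
a nearby coordinate sphere. The level sets of $u_j-\eps_jz$ form a smooth
inverse mean curvature flow in $M\times\mathbb R$. They are uniformly almost
area-minimizing and lie in thin slabs, so they are $C^1$-small graphs over the
model flow times $\mathbb R$. We now use the small perturbation theorem
\cite{Wy}: a solution of a degenerate parabolic equation which is sufficiently
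$C^0$-close to a smooth solution, near which the equation is smooth and
uniformly parabolic, is $C^{2,\alpha}$-close to it in the interior. Here the
speed $1/H$ is extended monotonically to $H<\eps_j$. With Schauder estimates,
this gives (b) and the second half of (c). The same argument applies on
$\{0<u<2t_0\}$.

For large $t$, $\Sigma_t$ is a smooth star-shaped flow in $\mathbb H^n$. So (d)
follows from the convergence theorem of \cite{Ge,Sc} and from
$|\Sigma_t|=\omega_k\lambda^k$.
\end{proof}

Eventual smoothness was proved for $n=3$ in \cite{SZ}, and in $\mathbb H^n$, by
reflection, in \cite{Ha,GLWZ}. To cross the interval $[t_0,t_1]$ we need smooth
mean convex leaves. The next result is a parabolic version of Gromov's
smoothing of mean convex sets \cite{Gr}.

\begin{proposition}\label{smooth}
Let $\Omega$ be compact with boundary $\partial_0\sqcup\partial_1$. Let
$v:\Omega\to[0,T]$ be Lipschitz, with $v=0$ on $\partial_0$ and $v=T$ on
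$\partial_1$. Suppose that, for some $c>0$, the level sets of each smooth
$\Phi$ touching $v$ from above with $\nabla\Phi\neq0$ satisfy
$H\geq|\nabla\Phi|+cv$ at the contact point. Then for each small $\theta>0$
there are increasing domains $E_t$, $t\in[\theta,T-\theta]$, with
\[
\{v\leq t-\theta\}\subset E_t\subset\{v\leq t+\theta\},
\]
and finitely many disjoint closed intervals, of total length at least
$T-3\theta$, over which the hypersurfaces $\partial E_t\setminus\partial_0$
form smooth foliations with $H\geq|\nabla t|>0$.
\end{proposition}

\begin{proof}
Let $d(x,t)=\operatorname{dist}(x,\{v\geq t\})$ for
$\theta/2\leq t\leq T-\theta/2$. It is nondecreasing in $t$, and locally
semiconcave in $x$ where it is positive. Fix a small $\ell>0$. Suppose that a
smooth $\Phi$ touches $d$ from below at $(x,t)$, where $\ell<d<3\ell$. Let $y$
be a nearest point of $\{v\geq t\}$. Identify $T_x\Omega$ and $T_y\Omega$ by
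parallel transport. For small $\xi$,
\[
\Phi\bigl(\exp_x\xi,v(\exp_y\xi)\bigr)
\leq\operatorname{dist}(\exp_x\xi,\exp_y\xi)\leq d(x,t)(1+C|\xi|^2).
\]
We have $|\nabla\Phi|=1$ and $\Phi_t\geq1/\operatorname{Lip}v$. Solving for $v$
therefore gives an upper test function at $y$. The hypothesis yields
\[
-\tr_{(\nabla\Phi)^\perp}\nabla^2\Phi\geq1/\Phi_t+c\theta/2-C\ell
\geq1/\Phi_t+c_1,\qquad c_1=c\theta/4,
\]
if $\ell$ is small. A function which is semiconcave in $x$ and monotone in $t$
has a parabolic second order expansion almost everywhere \cite[Appendix 2]{K}.
Hence, almost everywhere in $\{\ell<d<3\ell\}$, $\nabla^2d$ annihilates
$\nabla d$, and the other $k$ eigenvalues of $-\nabla^2d$ are at least
$-C/\ell$, with sum at least $1/d_t+c_1$. Put $\varphi=e^{-Nd}$, with
$N\geq kC/\ell+\operatorname{Lip}v+c_1$. At these points, for \emph{every}
hyperplane $\Pi$,
\begin{equation}\label{convex}
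\tr_\Pi\nabla^2\varphi\geq\frac{N^2\varphi^2}{-\varphi_t}+c_1N\varphi .
\end{equation}

Let $\tilde\varphi(x,t)$ be the average of
$\varphi(\exp_x(\eps\xi),t+\eps s)$ against a standard mollifier in $(\xi,s)$,
as in \cite{GW}. Put $E_t=\{\tilde\varphi(\cdot,t)<e^{-2N\ell}\}$. These sets
increase, and satisfy the required inclusions if $\ell$ and $\eps$ are small.

The map $t\mapsto d(\cdot,t)$ is continuous in the sup norm outside a countable
set. Choose a compact set of continuity times in $(\theta,T-\theta)$ of measure
greater than $T-3\theta$. For $t$ near this set and $\eps$ small, the average
at a point of $\{\tilde\varphi=e^{-2N\ell}\}$ involves only points with
$\ell<d<3\ell$. Locally it is an average of compositions of $\varphi$ with maps
$C^2$-close to the identity. Now $\varphi$ is semiconvex in $x$, the singular
parts of $\nabla^2\varphi$ and $-\varphi_t$ are nonnegative, and
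$(a_1,a_2)\mapsto a_1^2/a_2$ is convex. So $\tilde\varphi_t<0$, and Jensen's
inequality gives (\ref{convex}) for $\tilde\varphi$ up to an error $o(1)$ as
$\eps\to0$. Also $|\nabla\tilde\varphi|\leq(1+o(1))N\tilde\varphi$. The term
with $c_1$ absorbs these errors, so
$\tr_\Pi\nabla^2\tilde\varphi\geq|\nabla\tilde\varphi|^2/(-\tilde\varphi_t)$.

The equation $\tilde\varphi=e^{-2N\ell}$ thus defines $t$ as a smooth function
of $x$, with $H\geq|\nabla t|$ at its regular points. By Sard's theorem and
compactness, its regular values contain the required intervals.
\end{proof}

Fix $m_2<m_1\lambda_0^2$, of either sign, and put
\[
a=(\lambda^n-m_2)/\hat\lambda^n>0 .
\]
Since $d\hat\lambda/d\lambda=(\lambda/\hat\lambda)^{n-3}$,
\begin{equation}\label{ode}
nka+k^2\frac{da}{dU}=k\hat\lambda^{1-n}\frac{d(\hat\lambda^na)}{d\hat\lambda}
=nk\,e^{-2\sigma_*}=nk\,\frac{\lambda^n-m_1\lambda^2}{\hat\lambda^n}.
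\end{equation}
In particular $a$ is decreasing. By (\ref{model}), $\hat g$ and $a$ satisfy
(\ref{propeq}) wherever $u$ is a smooth flow for $g$. The same conclusion as in
Proposition \ref{prop} holds across the singular times.

\begin{proposition}\label{cross}
Let $L$ be so large that $g^L=g$ on $\{u\leq t_1+1\}$. If $\Sigma_{t_0}$ is
$a(t_0)$-fillable with respect to $\hat g$, then $\Sigma_{t_1}$ is
$a(t_1)$-fillable with respect to $\hat g$.
\end{proposition}

\begin{proof}
We use $g^L$ as base metric. Subtract a constant so that $U(t_0)=0$. Put
$T_1=U(t_1)$ and $T=T_1+1$. Let $\Omega=\{t_0\leq u\leq t_2\}$, where
$U(t_2)=T_1+2T$. Here $o(1)$ refers to $j\to\infty$.

\emph{Step 1: smooth metrics.} Apply Proposition \ref{reg} to $u_j$, obtaining
$\hat g_j$, $q_j$ and $U_j=U(u_j)$. Solve
$\frac{4k}{k-1}\Delta\xi_j=(\Div q_j)\xi_j$ in $(\Omega,\hat g_j)$, with
$\xi_j=1$ on $\partial\Omega$. In divergence form this equation is uniformly
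elliptic, with lower order coefficients $O(\eps_j)$. So it is solvable and
$\xi_j\to1$ uniformly \cite[Chapter 8]{GT}. By (\ref{regR}), the metric
$g_j=\xi_j^{4/(n-2)}\hat g_j$ satisfies
\begin{equation}\label{Rj}
R_{g_j}\geq-nk\,e^{-2\sigma_*(u)}-o(1)\quad\text{on }\{u\leq t_1\}.
\end{equation}
By Proposition \ref{end}(c), $g_j\to\hat g$ smoothly near $\Sigma_{t_0}$ and on
$\{u\geq t_1-\frac12\}$. After a cutoff we may assume that $g_j=\hat g$ in a
fixed neighborhood of $\Sigma_{t_0}\cup\{u\geq t_1\}$. We still have (\ref{Rj})
and $g_j=(1+o(1))\hat g_j$.

\emph{Step 2: a forced flow for $g_j$.} For $0<\eps<1/j$ solve, in
$(\Omega,g_j)$,
\begin{equation}\label{forced}
\Div\frac{\nabla v}{\sqrt{|\nabla v|^2+\eps^2}}
=\sqrt{|\nabla v|^2+\eps^2}-\eps+\frac vj,\qquad
v|_{\Sigma_{t_0}}=0,\quad v|_{\Sigma_{t_2}}=T.
\end{equation}
The constants $0$ and $T$ are barriers. For large $j$, $CU$ is an upper barrier
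near $\Sigma_{t_0}$, and $(U-T_1)/2$ is a lower barrier on $\{u\geq t_1\}$. At
an interior maximum of $|\nabla v|$, the term $v/j$ bounds $|\nabla v|$
independently of $\eps$, as in (\ref{jang}). So the continuity method gives a
solution. As $\eps\to0$, it subconverges to a Lipschitz function $v_j$ which
satisfies the hypotheses of Proposition \ref{smooth}.

We claim that $v_j\to\min(U,T)$ uniformly. The proof is a quantitative form of
the uniqueness argument in \cite{HI}, with errors uniform in $\eps$.
Integrating (\ref{forced}) bounds $\int|\nabla v|$. By (\ref{cal}),
(\ref{forced}) and integration by parts, both $f=U_j$ and $f=v$ satisfy
\[
\int|\nabla f|\leq\int\bigl(|\nabla(f+\phi)|+\phi|\nabla f|\bigr)+o(1)
\]
in $g_j$, for $\phi$ vanishing on $\partial\Omega$ and bounded in
$L^\infty\cap W^{1,1}$. So does $f=\min(U_j,T)$ when $\phi\leq0$.

Let $(f_1,f_2)$ be $(v,U_j)$ or $(\min(U_j,T),v)$. Fix $\theta>0$ and put
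$\zeta=f_1-(1+\theta)f_2$, so that $\zeta\leq o(1)$ on $\partial\Omega$. For
$s\geq\theta$ let
\[
I_i(s)=\int(\zeta-s)_+|\nabla f_i|,\qquad I=(1+\theta)I_2-I_1 .
\]
Take $\phi=-(\zeta-s)_+$ for $f_1$ and $\phi=(\zeta-s)_+/(1+\theta)$ for $f_2$.
This gives
\[
I_1-o(1)\leq-I'\leq I_2+o(1).
\]
Hence $\theta I_2\leq I+o(1)$ and $-\theta I'\leq I+o(1)$. Since $I=0$ for
$s\geq T+1$, Gronwall's inequality gives $I_1(\theta),I_2(\theta)\to0$. By the
Poincar\'e inequality, $(\zeta-\theta)_+\to0$ in $L^2$. As $\theta$ is
arbitrary, $v_j\to\min(U,T)$ in $L^1$.

Next, $\Div(e^{-v}\nabla v/\sqrt{|\nabla v|^2+\eps^2})$ is uniformly bounded.
Testing with $\phi(v-s)_\pm$ and letting $\eps\to0$ gives
\[
\int\phi|\nabla(v_j-s)_\pm|\leq C\int(\phi+|\nabla\phi|)(v_j-s)_\pm
\]
for all $s$ and all cutoff functions $\phi\geq0$. De Giorgi iteration bounds
$(v_j-s)_\pm$ on a ball by a constant times its average on the doubled ball,
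uniformly in $j$. So the convergence is locally uniform, and the barriers
control it near $\partial\Omega$. This proves the claim.

\emph{Step 3: propagation.} Regard $a$ as a function of $U$. Fix $\theta$, take
$j$ large, and apply Proposition \ref{smooth} to $v_j$, keeping only
$t\leq T_1-3\theta$. Then $|U-t|\leq2\theta$ on the leaf $\partial E_t$, and
$U\geq t-2\theta$ outside $E_t$. Define a continuous function $\tilde a(t)$ by
$\tilde a(0)=a(0)+C\theta$, with $\tilde a'=a'$ on the chosen intervals and
$\tilde a'=0$ elsewhere. Then $a+C\theta\leq\tilde a\leq a+C'\theta$.

If $C$ is large, independently of $\theta$, then (\ref{ode}), (\ref{Rj}) and
$H\geq|\nabla t|$ give (\ref{propeq}) for $\tilde a$ on each foliated region.
They also give $R_{g_j}\geq-nk\tilde a$ on each remaining region between
$\Sigma_{t_0}$ and $\Sigma_{t_1}$. Applying (F1) and Proposition \ref{prop}
alternately, we find that $\Sigma_{t_1}$ is $(a(T_1)+C'\theta)$-fillable. Let
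$\theta\to0$.
\end{proof}

\section{The proof of Theorem \ref{thm}}

Fix an admissible chart $\Psi$. We must show that $\m_\Psi\geq\mathfrak M$.

\emph{Step 1: a perturbation.} Let $\psi$ be the decaying solution of
$-\Delta\psi+n\psi=\phi$ with $\psi|_\Gamma=0$, where $\phi>0$ equals
$r^{-n-1}$ near infinity. Then $\psi>0$ in the interior, and the barrier
$r^{-n}-r^{-n-1}$ gives $\psi=O(r^{-n})$, with all derivatives. The metric
$(1+\eps\psi)^{4/(n-2)}g$ is AH with $R\geq-nk$. In it $\Gamma$ has the same
area, is strictly outer-minimizing, and has $H>0$ by Hopf's lemma. The mass and
$\max H$ change by $O(\eps)$. We work with this metric and accordingly increase
$h$ by $O(\eps)$.

\emph{Step 2: fill-ins along the flow.} Take $m_2<(1-h^2)\lambda_0^n$. Where
$H=|\nabla u|$, scaling shows that $\Sigma_t$ is $a(t)$-fillable for $\hat g$
exactly when
\begin{equation}\label{data}
\Bigl(\Lambda^2\gamma_t,\ \frac H{\sqrt{1-m_2\lambda^{-n}}}\Bigr),\qquad
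\Lambda^2=\frac{1-m_2\lambda^{-n}}{1-m_1\lambda^{2-n}},
\end{equation}
is $1$-fillable. At $t=0$ the second entry is less than $k$, and
$\Lambda\to\infty$ as $m_1\uparrow\lambda_0^{n-2}$. Choose $m_1$ so close to
$\lambda_0^{n-2}$ that (F2) applies and $m_2<m_1\lambda_0^2$. By Proposition
\ref{prop} on $[0,t_0]$ and Proposition \ref{cross}, $\Sigma_{t_1}$ is
$a(t_1)$-fillable for all large $L$.

For $t\geq t_1$ we form $\hat g$ from $u$ and the true metric $g$. By
Proposition \ref{end}, $H-|\nabla u|$ vanishes for $r\leq L$ and is
$O(\lambda^{-\tau})$ with its derivatives, uniformly in $L$. Put
$\kappa=\frac12\min\{1,\tau-2\}$. Both $\beta_*$ and $da/dU$ are
$O(\lambda^{2-n})$. So by (\ref{model}), inequality (\ref{propeq}) holds up to
an error $O(\lambda^{-n-2\kappa})$ supported in $\{r\geq L\}$.

To absorb this error, fix $0<\theta<m_1\lambda_0^2-m_2$ and replace $m_2$ in
the definition of $a$ by $m_2-\theta+\theta(\lambda(t_1)/\lambda)^\kappa$. Then
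$a$ still decreases, and the left side of (\ref{ode}) gains
$k\theta\kappa\lambda(t_1)^\kappa e^{-2\sigma_*}\lambda^{-n-\kappa}$. Hence
(\ref{propeq}) holds once $L$ is large, and we fix such an $L$. By Proposition
\ref{prop}, the data (\ref{data}) are $1$-fillable for every $t\geq t_1$, with
this variable $m_2$ and with $H$ replaced by $Y=H+o(\lambda^{-n})$.

\emph{Step 3: an extension to infinity.} By Proposition \ref{end}(d), the shape
operator of $\Sigma_t$ in $b$ is $I+\lambda^{-2}B_t$, with $B_t$ bounded in
$C^\infty(\mathbb S^k)$. Passing from $b$ to $g$ adds errors
$O(\lambda^{-\tau})$. Let $k(k-1)\mathcal K$ be the scalar curvature of
$F^2\gamma_0$. The Gauss equation and the evolution equation of $H$ give
\[
H=k+\tfrac k2\mathcal K\lambda^{-2}+o(\lambda^{-2}),\qquad
\partial_tH=-\mathcal K\lambda^{-2}+o(\lambda^{-2}).
\]
For large $t$ put $t'=t+k\log\Lambda$, so that
$t'-t=\frac k2m_1\lambda^{2-n}(1+o(1))$. Identify $\Sigma_t$ with $\Sigma_{t'}$
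along the normal flow. The fillable data of Step 2 then take the form
\begin{equation}\label{far}
\Bigl(\gamma_{t'}+\pi,\ H_{t'}+\tfrac k2\bigl(m_1\mathcal K+m_2-\theta+o(1)
\bigr)\lambda^{-n}\Bigr).
\end{equation}
Integrating $\partial_t\gamma=2B/|\nabla u|$ shows that $\pi=O(\lambda^{-n})$,
while its trace and its covariant derivatives are $O(\lambda^{-n-2\kappa})$.
Here we use that each angular derivative gains a factor $\lambda^{-1}$.

On the far end let $\bar g$ be the stretched metric given by $f=u$ and
\[
\beta=-(m_1\mathcal K+m_2-2\theta)\lambda^{-n}-\lambda^{-n-\kappa}.
\]
By (\ref{bar}),
\[
R_{\bar g}-R_g=nk\beta+k\lambda\,\partial_\lambda\beta+O(\lambda^{-n-2})
=k\kappa\lambda^{-n-\kappa}+O(\lambda^{-n-2}).
\]
Add $\chi(u-t')e^{2(u-t')/k}\pi$ to the metrics of the leaves in
$\{u\geq t'\}$. By (\ref{fol}), this changes the scalar and mean curvatures by
$O(\lambda^{-n-2\kappa})$. For large $t$ we obtain an exterior region with
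$R>-nk$. Its boundary has the metric in (\ref{far}) and strictly smaller mean
curvature.

Take a fill-in of (\ref{far}) with $j$ large, scale it slightly so that
$R>-nk$, and glue it in as in (F1). All our fill-ins are orientable, so this
gives an AH manifold without boundary with $R\geq-nk$. Near infinity its metric
is $g+S\,\nu\otimes\nu$. The second term contributes
$k\rho\beta+o(\rho\lambda^{-n})$ to the mass integrand. Since $r/\lambda\to F$,
the positive mass theorem gives
\begin{equation}\label{almost}
2\m_\Psi\geq\frac1{\omega_k}\int_{\mathbb S^k}
(m_1\mathcal K+m_2-2\theta)F^n .
\end{equation}

\emph{Step 4: an inequality on the sphere.} As $\int F^k=\omega_k$, H\"older's
inequality gives $\int F^n\geq\omega_k$. For $h>1$ this works against us,
because $m_2<0$. The loss is made up by
\begin{equation}\label{sphere}
\int_{\mathbb S^k}\mathcal KF^n\geq\int_{\mathbb S^k}F^n .
\end{equation}
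To prove it, let $x_1$ be a coordinate function on $\mathbb S^k$.
Stereographic projection writes $F^2\gamma_0$ as $G^2|dy|^2$ on $\mathbb R^k$,
with $G=(1-x_1)F$. Integration by parts gives
\[
\int_{\mathbb S^k}(1-x_1)\mathcal KF^n=\int_{\mathbb R^k}G^{k-3}|\nabla G|^2,
\qquad
\int_{\mathbb S^k}(1-x_1)F^n=\int_{\mathbb R^k}G^{k+1}.
\]
The sharp Gagliardo--Nirenberg inequality \cite[Theorem 1]{DD} with exponent
$(k+1)/(k-1)$, applied to $G^{(k-1)/2}$, states that
\[
\int G^{k+1}\leq c_k\Bigl(\int G^k\Bigr)^{2/k}\int G^{k-3}|\nabla G|^2,
\]
with equality for $G=2/(1+|y|^2)$. This extremal corresponds to
$F=\mathcal K=1$, so $c_k\omega_k^{2/k}=1$. Since $\int G^k=\omega_k$, we get
(\ref{sphere}) with the weight $1-x_1$. Adding the same inequality with the
weight $1+x_1$ proves (\ref{sphere}).

From (\ref{almost}) and (\ref{sphere}),
\[
2\m_\Psi\geq(m_1+m_2-2\theta)\,\frac1{\omega_k}\int F^n,\qquad
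1\leq\frac1{\omega_k}\int F^n\leq C .
\]
The upper bound comes from Proposition \ref{end}(a). It is independent of
$m_1,m_2,\theta,L$ and of the perturbation in Step 1. Now let $\theta\to0$,
then $m_1\uparrow\lambda_0^{n-2}$, then $m_2\uparrow(1-h^2)\lambda_0^n$, and
finally remove the perturbation. The first factor tends to $2\mathfrak M\geq0$.
Hence $\m_\Psi\geq\mathfrak M$ for every admissible chart, which proves Theorem
\ref{thm}. \qed

\end{document}
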